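# On Rank Estimators with Nearly as Many Covariates as Observations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rank estimators, such as Han's maximum rank correlation estimator, maximize a discontinuous and nonconcave criterion. With $p$ covariates and $n$ observations they are consistent when $p/n\to0$, but the normal approximation of Fan, Han, Li and Zhou (2020) needs roughly $p=o(n^{1/6})$. We prove that inference remains valid far beyond this range, and beyond the barrier $p=\sqrt n$. First, if the regressor of interest has an approximately linear conditional mean, its estimated coefficient is asymptotically normal, with the classical variance and no correction, for $p$ as large as $n$ divided by a power of $\log n$. The controls need not be Gaussian, symmetric or continuous, and no sparsity is assumed. Second, without the linearity condition, normality holds for $p$ up to $n^{2/3}$, apart from logarithms, around an explicit bias. Third, a block jackknife gives valid confidence intervals in both cases, with no step size to choose. The main tool is an inequality showing that maximization over many nuisance coefficients smooths a discontinuous criterion.

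**Keywords:** Hoeffding decomposition, jackknife, many covariates, maximum rank correlation.

**JEL Codes:** C14, C55.

## 1 Introduction

### 1.1 The Set-up, Motivation, and Main Results

Let $(Y_i,X_i)$, $i=1,\dots,n$, be a random sample, where $X=(X_0,W^\top)^\top$ and $W\in\mathbb R^p$. Both $p$ and the law of the data may change with $n$. Write $U_\theta=X_0+W^\top\theta$. Given a weight function $\omega$ with values in $[0,1]$, a rank estimator is any measurable maximizer
$$\hat\theta_n\in\arg\max_{\theta\in\Theta}\Gamma_n(\theta),\qquad \Gamma_n(\theta)=\frac1{n(n-1)}\sum_{i\ne j}\omega(Y_i,Y_j)\,1(U_{i\theta}>U_{j\theta}).\tag{1.1}$$
The estimators of Han (1987), Cavanagh and Sherman (1998), and Khan and Tamer (2007) have this form. For fixed $p$ they are asymptotically normal, with a sandwich variance (Sherman, 1993).

Fan, Han, Li and Zhou (2020) asked how fast $p$ may grow. They proved consistency when $p/n\to0$. For normality of a contrast $\gamma^\top\hat\theta_n$ they required $\log(n/p^2)\,p^{3/2}/n^{1/4}\to0$, and they advised caution when covariates are numerous. This leaves a wide range of dimensions in which the estimator is consistent but comes without a confidence interval.

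We prove three results about the exact, unsmoothed maximizer in (1.1). Logarithmic factors are omitted in this summary.

1. Let $\eta$ measure how far the conditional mean of $\gamma^\top W$, given the response, the index and the remaining regressors, is from being linear. The classical normal approximation holds if $p\ll n$ and $\eta p\ll\sqrt n$ (Theorem 2.2). When $\eta=0$, the estimator is therefore asymptotically normal in essentially the whole range in which it is consistent.
2. With no condition on $\eta$, the contrast is asymptotically normal around an explicit bias of order at most $p/n$, provided $p\ll n^{2/3}$ (Theorem 2.3).
3. Recomputing the estimator on a few blocks of the data removes the bias and supplies a standard error (Theorem 2.4). The user need not know which of the two cases applies.

### 1.2 The Generalized Regression Model with Many Controls

Suppose that $Y=D(U_{\theta_0}+\epsilon)$, where $D$ is an unknown nondecreasing function and $\epsilon$ is independent of $X$. Han's estimator takes $\omega(y,y')=1(y>y')$. In applications, interest usually lies in a few coefficients, and the other regressors are controls.

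For instance, let $Y$ record a purchase, and let the parameter of interest be the trade-off between price and quality. If these two regressors are linear in the controls up to an independent Gaussian error, then $\eta=0$. We also have $\eta=0$ when testing that a randomized treatment has no effect. In both examples the controls can be discrete, skewed and mutually dependent. Section 3 gives primitive conditions.

### 1.3 A Brief Review of Related Works and Technical Challenge

The question of how many parameters an M-estimator can bear goes back to Huber (1973). For linear models there are answers well beyond $p=\sqrt n$ (Portnoy, 1985; Mammen, 1989; Cattaneo, Jansson and Newey, 2018; Lei, Bickel and El Karoui, 2018). In nonlinear problems a bias of order $p/n$ can appear (Portnoy, 1988). Cattaneo, Jansson and Ma (2019) remove such a bias by the jackknife. Lin et al. (2024) show that the jackknife works up to $p\approx n^{2/3}$ for three times differentiable estimating equations. Theorem 2.3 reaches the same exponent for a discontinuous criterion.

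Results for nonlinear index models with $p$ comparable to $n$ typically assume that the whole design is Gaussian, elliptical or rotationally invariant (Sur and Candès, 2019; Eftekhari, Banerjee and Ritov, 2021; Sawaya, Uematsu and Imaizumi, 2024; Liu, Adhikari and Pandit, 2026). Our condition concerns a single conditional mean. It is related to the linearity conditions of Ruud (1983) and Li and Duan (1989).

For rank estimators, Subbotin (2008) bounds the error of the normal approximation in fixed dimension. Khan, Lan, Tamer and Yao (2021) allow $p$ to grow, but study different, iterative estimators. We know of no earlier normal limit for (1.1) with $p$ larger than $\sqrt n$.

The usual proof bounds the Euclidean norm of the Bahadur remainder. That route stops at $p=\sqrt n$, since the remainder contains second-order terms of norm about $p/n$. Finer methods differentiate a first-order condition, and (1.1) has none.

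We work instead with the criterion maximized over the nuisance coefficients, viewed as a function of the $n$ index values. This function is discontinuous, but it is constant along a subspace of dimension $p-1$. Theorem 2.1 shows that such an invariance forces all Hoeffding components of degree somewhat below $p$ to be smooth. After an explicit quadratic term is subtracted, the remaining components are $o_P(1/n)$. The profile criterion can then be differentiated after all.

### 1.4 Notation

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, and $\|\cdot\|_r$ for the $L^r$ norm. The empirical measure is $\mathbb P_n$, and $\Rightarrow$ denotes convergence in distribution. The positive constants $c,C$ do not depend on $n$ or $p$. Since (1.1) uses only differences of covariates, we assume $\mathbb EX=0$. Put $U=U_{\theta_0}$ and $Z=(Y,U,W)$. A primed random variable is an independent copy.

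### 1.5 Paper Organization

Section 2 states the inequality and the main theorems. Section 3 applies them to three rank estimators. All proofs are in the appendix.

## 2 Asymptotic Theory for the Rank Estimator

### 2.1 A Gradient Inequality for Profiled Criteria

Let $\mathbf u=(u_1,\dots,u_n)$ have independent coordinates, whose densities have Fisher information for location at most $\mathcal I$. A square integrable function $\rho(\mathbf u)$ has an orthogonal Hoeffding decomposition $\rho=\sum_S\rho_S$. The component $\rho_S$ depends only on the coordinates in $S$ and has mean zero in each of them. We call $|S|$ its degree.

Let $\mathbf u^{(i)}$ be $\mathbf u$ with its $i$th coordinate redrawn. Following Efron and Stein (1981) and Boucheron et al. (2005), put
$$\mathcal V=\sum_{i=1}^n\mathbb E\big[\{\rho(\mathbf u)-\rho(\mathbf u^{(i)})\}_+^2\,\big|\,\mathbf u\big].$$

**Theorem 2.1.** *Let $\mathbf G$ be an $n\times p$ matrix, and let $k\ge1$ and $J\ge2$ be integers. Suppose that, for some $\mu>0$, we have $|\mathbf G^\top a|^2\ge\mu|a|^2$ whenever $a$ has at most $k$ nonzero entries. Let $\Phi$ be a bounded measurable function with*
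$$\Phi(\mathbf u+\mathbf Gb)=\Phi(\mathbf u)\quad\text{for all }\mathbf u\text{ and }b.$$
*Let $Q$ be bounded with a bounded continuous gradient. Define*
$$\rho=\Phi-Q,\qquad \bar\rho=\sum_{|S|\le k}(1+|S|/k)^{-J}\rho_S .$$
*Then $\bar\rho$ has a bounded continuous gradient, and:*

(i) $\mathbb E|\nabla\bar\rho|^2\le\mu^{-1}\big(3\mathcal I\|\mathbf G\|^2\,\mathbb E\mathcal V+2\,\mathbb E|\mathbf G^\top\nabla Q|^2\big)$;

(ii) $\mathbb E(\rho-\bar\rho)^2\le J\,\mathbb E\mathcal V/k$;

(iii) $\mathbb P\big\{\rho-\bar\rho>3(J^3\|\mathcal V\|_{J/2}/k)^{1/2}\big\}\le2\cdot4^{-J}$.

A Poincaré inequality bounds $\mathbb E\mathcal V$ by a gradient. Part (i) goes in the opposite direction. This is impossible without the invariance, as a rapidly oscillating function of $u_1$ shows. Any criterion that is maximized over the coefficients of regressors $\mathbf G$ has the invariance, however irregular it may be.

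### 2.2 Main Results

Let $\Gamma=\mathbb E\Gamma_n$ and $a(y,y')=\omega(y,y')-\omega(y',y)$. Define
$$q(y,u;y',u')=\omega(y,y')1(u>u')+\omega(y',y)1(u'>u),$$
$$T_\theta(y,u)=\mathbb E\,q(y,u;Y,U_\theta),\qquad \tau(Z;\theta)=T_\theta(Y,U_\theta),\qquad V=\nabla^2\Gamma(\theta_0).$$
The classical influence function is $\varphi=-V^{-1}\nabla\tau(\cdot\,;\theta_0)$. For a unit vector $\gamma$, which may depend on $n$, the sandwich variance is $\sigma_\gamma^2=\mathbb E(\gamma^\top\varphi)^2$.

**Assumption 1.** (i) There is a real function $\mathsf o$ such that $a(y,y')>0$ implies $\mathsf o(y)>\mathsf o(y')$. (ii) $(U-U')\,\mathbb E\{a(Y,Y')\mid X,X'\}\ge0$. (iii) $\Theta$ contains the ball of radius $c$ around $\theta_0$, and $\lambda_{\min}(-V)\ge c$.

**Assumption 2.** (i) The vector $(U,W)$ has subgaussian norm at most $C$, and its covariance matrix is at least $cI$. (ii) $\mathbb P(|W|^2<cp)\le Cp^{-4}$.

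**Assumption 3.** Given $(Y,W)$, the index $U$ has a positive density $f(u\mid y,w)$, and $|\partial_u^j\log f|\le C$ for $j=2,\dots,5$.

Assumption 1 consists of the usual monotonicity and curvature conditions. Assumption 2(ii) holds, for example, if the coordinates of $W$ are independent. It also holds if a fixed fraction of them are dummies with probabilities bounded away from 0 and 1. Assumption 3 is stronger than the smoothness imposed by Fan et al. (2020), but it requires only $X_0$ to be continuous.

Let $G=(I-\gamma\gamma^\top)W$ be the nuisance regressors. Let
$$\xi=v^\top W-\alpha U,\qquad \gamma^\top v=1,\tag{2.1}$$
be the residual from the population least squares regression of $\gamma^\top W$ on $(U,G)$. Define
$$m(Y,U,G)=\mathbb E(\xi\mid Y,U,G),\qquad \eta=\|m\|_{10}+\|\partial_um\|_{10}.$$
If $Y$ depends on $X$ only through $U$, then $\eta=0$ exactly when $\mathbb E(\gamma^\top W\mid U,G)$ is linear.

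In the next two theorems $C_0$ is a sufficiently large absolute constant, which we have not tried to optimize.

**Theorem 2.2.** *Suppose that Assumptions 1–3 hold, and that*
$$p(\log n)^{C_0}=o(n),\qquad \eta\,p(\log n)^{C_0}=o(\sqrt n).$$
*Then $\gamma^\top(\hat\theta_n-\theta_0)=\mathbb P_n\gamma^\top\varphi+o_P(n^{-1/2})$, and*
$$\sqrt n\,\gamma^\top(\hat\theta_n-\theta_0)/\sigma_\gamma\Rightarrow N(0,1).$$

The first condition cannot be improved beyond its logarithm. Once the matrix of nuisance regressors has rank $n$, every value of $\gamma^\top\theta$ is taken by some maximizer of $\Gamma_n$ on $\mathbb R^p$.

For general designs, define
$$B_\gamma=-\mathbb E\Big\{\nabla^2\tau(Z;\theta_0)[V^{-1}\gamma,\varphi(Z)]+\tfrac12\nabla^3\Gamma(\theta_0)[V^{-1}\gamma,\varphi(Z),\varphi(Z)]\Big\}.$$
This is the familiar second-order bias formula, applied to the Hájek projection of $\Gamma_n$. It satisfies $|B_\gamma|\le Cp$.

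**Theorem 2.3.** *Suppose that Assumptions 1–3 hold and $p^{3/2}(\log n)^{C_0}=o(n)$. Then*
$$\gamma^\top(\hat\theta_n-\theta_0)=\mathbb P_n\gamma^\top\varphi+B_\gamma/n+o_P(n^{-1/2}),$$
*and $\sqrt n\{\gamma^\top(\hat\theta_n-\theta_0)-B_\gamma/n\}/\sigma_\gamma\Rightarrow N(0,1)$.*

For inference we combine the split-sample jackknife of Quenouille (1949) with the block $t$-statistic of Ibragimov and Müller (2010). Fix $K\ge2$ and split the sample into $K$ blocks of equal size. Let $\hat\theta^{(l)}$ be the estimator computed on block $l$, and let $\bar\theta$ be the average of these estimators. Put
$$\hat\theta^{\rm J}=\frac{K\hat\theta_n-\bar\theta}{K-1},\qquad \widehat{\rm se}^2=\frac1{K(K-1)}\sum_{l=1}^K\{\gamma^\top(\hat\theta^{(l)}-\bar\theta)\}^2.$$

**Theorem 2.4.** *Under the conditions of either Theorem 2.2 or Theorem 2.3,*
$$\sqrt n\,\gamma^\top(\hat\theta^{\rm J}-\theta_0)/\sigma_\gamma\Rightarrow N(0,1),\qquad \gamma^\top(\hat\theta^{\rm J}-\theta_0)/\widehat{\rm se}\Rightarrow t_{K-1}.$$

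## 3 Asymptotic Properties of Three Rank Estimators

We verify the assumptions for some standard models.

**Condition 1.** Assumption 2 holds, and $\Theta$ contains a ball of fixed radius around $\theta_0$. The density of $X_0$ given $W$ is positive, and the derivatives of its logarithm of orders 2 to 5 are bounded by $C$. The error $\epsilon$ is independent of $X$ and is standard normal or logistic.

**Condition 2.** One of the following holds.

(a) $X$ is elliptically distributed.

(b) $X$ splits into blocks $X_A$ and $X_B$, where $X_A$ contains $X_0$ and every regressor on which $\gamma$ puts weight. The block $X_A$ is a linear function of $X_B$ plus an independent Gaussian vector.

(c) $\gamma$ selects a single regressor. Its true coefficient is zero, and its conditional mean given the other regressors is linear.

The estimators do not use the error distribution. In case (b), the controls $X_B$ are restricted only by Assumption 2.

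### 3.1 Han's Maximum Rank Correlation Estimator

Let $Y=D(U+\epsilon)$ for a fixed, nonconstant, nondecreasing $D$, and let $\omega(y,y')=1(y>y')$. This covers binary choice, ordered choice, censored regression and transformation models.

**Corollary 3.1.** *Suppose that Condition 1 holds.*

(i) *If $p^{3/2}(\log n)^{C_0}=o(n)$, the conclusions of Theorems 2.3 and 2.4 hold.*

(ii) *If Condition 2 holds and $p(\log n)^{C_0}=o(n)$, the conclusions of Theorems 2.2 and 2.4 hold.*

### 3.2 Cavanagh and Sherman's Rank Estimator

In the same model, let $\omega(y,y')=M(y)$. Here $M$ is a fixed nondecreasing function with values in $[0,1]$, and $M\circ D$ is not constant.

**Corollary 3.2.** *Both parts of Corollary 3.1 hold for this estimator.*

### 3.3 Khan and Tamer's Rank Estimator for Duration Models

Let $\mathsf c$ be a real censoring variable with a fixed law, independent of $(X,\epsilon)$, and let $D$ be strictly increasing. We observe $Y=(\tilde Y,\delta)$, where $\tilde Y=D\{\min(U+\epsilon,\mathsf c)\}$ and $\delta=1(U+\epsilon\le\mathsf c)$. The weight is $\omega(y,y')=\delta'\,1(\tilde y'<\tilde y)$.

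**Corollary 3.3.** *Both parts of Corollary 3.1 hold for this estimator.*

## Concluding Remarks

The discontinuity of the rank criterion does not confine inference to small dimensions. Under one linearity condition, the classical normal approximation holds almost up to $p=n$. Without it, jackknifed inference is valid almost up to $p=n^{2/3}$.

These results are asymptotic, and they do not contradict the poor small-sample approximations reported by Fan et al. (2020). We do not know whether the exponent $2/3$ can be raised for general designs, or whether the logarithms can be removed. The kernel-weighted estimator of Abrevaya and Shin (2011) is not covered.

## A Appendix

### A.1 Additional Notation

Translate the parameter so that $\theta_0=0$ and $U_\theta=U+W^\top\theta$. Derivatives of $\tau$ and $\Gamma$ without an argument are taken at $0$. We write $T'_\theta$ for the derivative of $T_\theta(y,u)$ in $u$, and $\dot T_\theta$ for its gradient in the subscript. Bold letters stack the $n$ observations. Put
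$$\kappa=p/n,\qquad L=\mathbb P_n\varphi,\qquad \zeta=\gamma^\top L,\qquad \tilde\Gamma_n(\theta)=\mathbb P_n\tau(\cdot\,;\theta)-\Gamma(\theta).$$
Under either main theorem, $\kappa\le(\log n)^{-C_0}$ for large $n$.

We write $a\lesssim b$ or $a=\tilde O(b)$ if $|a|\le C(\log n)^{c}b$, where the exponent is absolute and does not depend on $C_0$. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability at most $\exp(-c\log^4n)$. The variables to which we apply this term are bounded by a fixed polynomial in $n$ and $\max_i|(U_i,W_i)|$. Their w.o.p. bounds therefore also hold in $L^r$ for $r\le\log^2n$, up to an error smaller than any power of $1/n$.

### A.2 Proof of Theorem 2.1

Let $E_i$ integrate out $u_i$. The operator $\mathcal L=\sum_i(1-E_i)$ multiplies $\rho_S$ by $|S|$. Write $\Delta_ig=g(\mathbf u)-g(\mathbf u^{(i)})$. Exchangeability gives
$$\mathbb E(g\,\mathcal L\rho)=\sum_i\mathbb E\{(\Delta_ig)_+\Delta_i\rho\},\qquad \mathbb E\mathcal V=\sum_i\|(1-E_i)\rho\|_2^2=\sum_S|S|\,\|\rho_S\|_2^2.\tag{A.1}$$

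*Smoothness.* Let $|S|\le k$. The rows of $\mathbf G$ indexed by $S$ are linearly independent. Hence $\Phi(\mathbf u)=\Phi(0_S,\mathbf u_{S^c}-M\mathbf u_S)$ for some matrix $M$, and
$$\mathbb E(\Phi\mid\mathbf u_S)=\int\Phi(0_S,z)\,f_{S^c}(z+M\mathbf u_S)\,dz .$$
The joint density $f_{S^c}$ has an integrable gradient, so this function has a bounded continuous gradient. The same follows for $\bar\rho$.

Mollifications of $\Phi$ keep the invariance and converge almost everywhere. By the invariance, they also converge almost everywhere on the slice $\mathbf u_S=0$. The gradients above then converge pointwise and boundedly. In proving (i) we may thus assume that $\Phi$ is smooth, so that $\mathbf G^\top\nabla\rho=-\mathbf G^\top\nabla Q$.

*(i)* Split $\partial_i\rho=a_i+b_i$, where $b_i=E_i\partial_i\rho$. Integration by parts and Cauchy–Schwarz give $\sum_i\|b_i\|_2^2\le\mathcal I\,\mathbb E\mathcal V$.

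The Hoeffding component of $a_i$ on $S$ is $a_{i,S}=(1-E_i)\partial_i\rho_S$, which vanishes unless $i\in S$. For $|S|\le k$, the random vector $(a_{i,S})_i$ therefore has at most $k$ nonzero entries. By orthogonality,
$$\mu\sum_{|S|\le k}\sum_i\|a_{i,S}\|_2^2\le\sum_S\mathbb E\big|\mathbf G^\top(a_{i,S})_i\big|^2=\mathbb E|\mathbf G^\top a|^2\le2\,\mathbb E|\mathbf G^\top\nabla Q|^2+2\|\mathbf G\|^2\mathcal I\,\mathbb E\mathcal V.$$
Now use $\|\partial_i\bar\rho\|_2^2\le\sum_{|S|\le k}\|a_{i,S}\|_2^2+\|b_i\|_2^2$ and $\mu\le\|\mathbf G\|^2$.

*(ii)* The coefficient of $\rho_S$ in $\rho-\bar\rho$ lies between $0$ and $\min(1,J|S|/k)$. Apply (A.1).

*(iii)* We use an exchangeable-pair argument in the style of Chatterjee (2007). The resolvent $\mathcal R=(1+\mathcal L/k)^{-1}$ is a Markov operator. The function $e=\rho-\mathcal R\rho$ satisfies $ke=\mathcal L(\rho-e)$. Apply the first identity in (A.1) to $g=e_+^{J-1}$ and $\rho-e$. By convexity,
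$$k\,\mathbb Ee_+^J\le(J-1)\,\mathbb E\Big\{e_+^{J-2}\sum_i(\Delta_ie)_+(\Delta_i\rho-\Delta_ie)_+\Big\}\le\frac{J-1}4\,\mathbb E(e_+^{J-2}\mathcal V).$$
Let $x=(J\|\mathcal V\|_{J/2}/k)^{1/2}$. Hölder's inequality gives $\|e_+\|_J\le x/2$. Since $\rho-\mathcal R^J\rho=\sum_{j<J}\mathcal R^je$, we get $\mathbb P(\rho-\mathcal R^J\rho>2Jx)\le4^{-J}$. Also $\|\mathcal R^J\rho-\bar\rho\|_2^2\le4^{-J}\mathbb E\mathcal V/k\le4^{-J}x^2$. Chebyshev's inequality finishes the proof. ∎

We record one more consequence of the decomposition. The component of $\sum_i(1-E_i)g_i$ on $S$ is $\sum_{i\in S}g_{i,S}$. Hence
$$\text{the part of degree at most }k\text{ of }\sum_i(1-E_i)g_i\text{ has squared }L^2\text{ norm at most }k\sum_i\|g_i\|_2^2.\tag{A.2}$$

### A.3 Some Auxiliary Lemmas

**Lemma A.1.** (a) *For $0\le j\le5$, $\partial_u^jf$ is uniformly bounded, and so is its $L^1(du)$ norm. Given $(Y,W)$, the score $\ell=\partial_u\log f$ is centered and uniformly subgaussian. The derivatives of $T_\theta(y,u)$ in $(u,\theta)$ up to order six are bounded in operator norm.*

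(b) $\Gamma(0)-\Gamma(\theta)\ge c\min(|\theta|^2,1)$ *for all* $\theta\in\mathbb R^p$.

(c) *We have $\nabla\Gamma(\theta)=\mathbb E\{WT'_\theta(Y,U_\theta)\}=\mathbb E\dot T_\theta(Y,U_\theta)$ and $\mathbb E\{U_\theta T'_\theta(Y,U_\theta)\}=0$. Moreover, for all $v$ and $\alpha$,*
$$\mathbb E\{(v^\top W-\alpha U)\,\partial_u\nabla\tau\}=Vv.\tag{A.3}$$

(d) $c\le\sigma_\gamma\le C$, *and* $\sqrt n\,\zeta/\sigma_\gamma\Rightarrow N(0,1)$.

*Proof.* (a) Assumption 3 gives $f(u+t)\ge f(u)\exp\{t\ell(u)-Ct^2/2\}$. Integrating in $u$ shows that $\ell$ is centered and subgaussian. Integrating in $t$ shows that $f\le Ce^{-c\ell^2}$. Also $|\partial_u^jf|\le C(1+|\ell|)^jf$. The claim about $T_\theta$ follows from
$$T_\theta(y,u)=\mathbb E\,\omega(Y,y)+\mathbb E\Big\{a(y,Y)\int_{-\infty}^{u-W^\top\theta}f(x\mid Y,W)\,dx\Big\}.$$

(b) By Assumption 1(ii), $2\{\Gamma(0)-\Gamma(\theta)\}$ is the expectation of $|\mathbb E\{a(Y,Y')\mid X,X'\}|$ on the event $(U-U')(U_\theta-U'_\theta)<0$. This event grows along each ray from $0$. In particular $\nabla\Gamma(0)=0$. Near $0$, the bound follows from Assumption 1(iii) and the bounded third derivative. Monotonicity along rays extends it to $\mathbb R^p$.

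(c) The formulas for $\nabla\Gamma$ follow from the symmetry of $q$. Next,
$$\mathbb E\{U_\theta T'_\theta(Y,U_\theta)\}=\int u\,\mathbb E\{a(Y,Y')f(u-W^\top\theta\mid Y,W)f(u-W'^\top\theta\mid Y',W')\}\,du,$$
which vanishes because $a$ is antisymmetric. Differentiating these identities at $\theta=0$ gives (A.3).

(d) The variable $\gamma^\top\varphi$ is centered and uniformly subgaussian. By (A.3) and integration by parts, $1=\mathbb E\{(\gamma^\top W)\,\ell\,\gamma^\top\varphi\}\le C\sigma_\gamma$. Lyapunov's theorem applies. ∎

**Lemma A.2.** *Statements (a)–(d) hold w.o.p.*

(a) *$\|\mathbf W\|\le C\sqrt n$. Every submatrix of $\mathbf W$ with $r$ rows has norm $\lesssim\sqrt{p+r}$.*

(b) *$\sup_\theta|\Gamma_n-\Gamma|\lesssim\sqrt\kappa$. For all $\theta$ and all intervals $\mathcal J$, we have $\mathbb P_n(U_\theta\in\mathcal J)\lesssim|\mathcal J|+\kappa$.*

(c) *$|L|+\max_i|W_i^\top L|\lesssim\sqrt\kappa$ and $\zeta\lesssim n^{-1/2}$.*

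(d) *Let $M(z;\theta)$ be a matrix with at most $p$ rows and columns, Lipschitz in $\theta$ with constant $C(1+|w|)^4$. Suppose that $|b^\top Mb'|\le C(1+|w^\top v|)(1+|w^\top b|)(1+|w^\top b'|)$ for a fixed bounded $v$ and all unit $b,b'$, padding with zeros if necessary. Then $\sup_{|\theta|\le1}\|(\mathbb P_n-\mathbb P)M\|\lesssim\sqrt\kappa$.*

*In addition:*

(e) *If $p\ge n^{1/3}$, then with probability tending to one, $|\mathbf G^\top a|^2\ge cp|a|^2$ for all $a$ with at most $p/\log^2n$ nonzero entries.*

(f) *Let $g_1(Z),g_2(Z)\in\mathbb R^p$ be centered, with all unit projections bounded in $L^4$. Then $(\mathbb P_ng_1)^\top\mathbb P_ng_2$ has mean $\mathbb E(g_1^\top g_2)/n$ and variance $O(p/n^2)$.*

*Proof.* Parts (a), (d), and the bounds on $|L|$ and $\zeta$ follow from Bernstein's inequality and a union bound over nets and row sets (Vershynin, 2012). In (d), first truncate $w^\top v$ at $\log^2n$. Part (b) follows from the standard and the relative Vapnik–Chervonenkis inequalities for half-spaces and slabs. For $W_i^\top L$, the contribution of observation $i$ to $L$ gives $\tilde O(\kappa)$, and the rest of $L$ is independent of $W_i$. Part (f) is a direct calculation.

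For (e), Assumption 2 gives $\min_i|G_i|^2\ge cp$ with probability tending to one. Take disjoint row sets $S,S'$ of size at most $r=p/\log^2n$, and unit vectors $a,a'$. Outside an event of probability $e^{-p}$, we have $|\mathbf G_S^\top a|\le C\sqrt p$. Given $\mathbf G_S$, the variable $a'^\top\mathbf G_{S'}\mathbf G_S^\top a$ is subgaussian. A union bound gives $\|\mathbf G_{S'}\mathbf G_S^\top\|\le C\sqrt{pr\log n}=o(p)$ for all such $S,S'$. Averaging over partitions of the support of $a$ shows that the off-diagonal part of $|\mathbf G^\top a|^2$ is $o(p)|a|^2$. ∎

For $\vartheta=(\theta_1,\theta_2)$, let $R_n(\vartheta)$ be the U-statistic with the degenerate kernel
$$h_\vartheta(z,z')=q(y,u_{\theta_1};y',u'_{\theta_2})-T_{\theta_2}(y,u_{\theta_1})-T_{\theta_1}(y',u'_{\theta_2})+\mathbb ET_{\theta_2}(Y,U_{\theta_1}).$$
Then $\Gamma_n(\theta)=\tilde\Gamma_n(\theta)+R_n(\theta,\theta)/2$.

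We use the inequality of Giné, Latała and Zinn (2000), combined with decoupling (de la Peña and Montgomery-Smith, 1995). For a bounded degenerate kernel $h$ and $x\ge1$, with probability at least $1-Ce^{-x}$,
$$\Big|\sum_{i\ne j}h(Z_i,Z_j)\Big|\le C\big(n\|h\|_2x^{1/2}+n\|h\|_{L^2\to L^2}\,x+\sqrt n\,\beta x^{3/2}+\|h\|_\infty x^2\big),\tag{A.4}$$
where $\beta^2=\sup_z\mathbb E\{h^2(z,Z)+h^2(Z,z)\}$.

**Lemma A.3.** (a) *W.o.p., for all $\vartheta,\vartheta'$ in the unit ball and $\delta=\max(|\vartheta-\vartheta'|,\kappa)$,*
$$R_n(\vartheta)-R_n(\vartheta')\lesssim\sqrt{p\delta}/n+\kappa\delta.$$

(b) *For each fixed $|e|\le1$, we have $\|R_n(L+e,L)\|_2\lesssim\kappa^2+1/n$.*

*Proof.* (a) First take $\vartheta,\vartheta'$ in an $n^{-5}$-net. We use $x=p\log^4n$, which permits a union bound. Let $d(z)=\sum_{l=1,2}|w^\top(\theta_l-\theta_l')|$. The difference of the two $q$-kernels is bounded in absolute value by
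$$1\{|u_{\theta_1}-u'_{\theta_2}|\le d(z)+d(z')\}.$$

Call $z$ regular if $d(z)\le\delta\log n$. Restricted to pairs of regular points, this bound has integral $\tilde O(\delta)$ in each argument. By Schur's test, the degenerate projection of the restricted difference has $\|h\|_2^2+\beta^2+\|h\|_{L^2\to L^2}\lesssim\delta$. So (A.4) gives the stated bound for this part.

A point is irregular with probability at most $n^{-3}$. Outside an event of probability $e^{-x}$, there are at most $x$ irregular observations. By Lemma A.2(a), their values $d(Z_i)$ sum to $\tilde O(p\delta)$. Charge each remaining pair to its member with the larger $d$. By Lemma A.2(b), these pairs contribute
$$\lesssim n^{-1}\sum_{i\text{ irregular}}\{d(Z_i)+\delta\}\lesssim\kappa\delta.$$
Their Hoeffding projections obey the same bound, up to $O(n^{-3})$.

Finally, w.o.p. rounding to the net changes the $q$-kernel by at most $1(|u_{\theta_1}-u'_{\theta_2}|\le n^{-4})$, and the smooth terms by $O(n^{-4})$. By (A.4), the U-statistic of this indicator is $\tilde O(\kappa^2)$.

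(b) Expand the square. Each term is a product of two kernels and involves a set $I$ of at most four observations. Let $l\in\{4,2,0\}$ count those that appear in only one kernel. Such terms make up a fraction $O(n^{-(4-l)/2})$ of all terms. It therefore suffices to bound each expectation by $\tilde O(\kappa^l)$.

Let $L^-$ be $L$ with the summands in $I$ removed. For $t\in[0,1]^I$, put
$$\theta(t)=L^-+n^{-1}\sum_{i\in I}t_i\varphi(Z_i).$$
Let $\Xi(t)$ be the expectation of the product with $\theta(t)$ in place of $L$. By degeneracy, $\Xi(t)=0$ if $t_i=0$ for one of the $l$ single indices. Thus $\Xi(1,\dots,1)$ is an $l$-fold mixed difference.

Restrict the expectation to $\max_{i\in I}|W_i|\le\sqrt p\log n$, at a cost $O(n^{-4})$. Condition on everything except $(U_i)_{i\in I}$, and change variables to $\tilde u_i=u_i+W_i^\top\theta(t)$. The functions $u\mapsto W_i^\top\varphi(Y_j,u,W_j)/n$ have $C^5$ norm $\tilde O(\kappa)=o(1)$. So the change of variables is a diffeomorphism. By Lemma A.1(a), each $t$-derivative of order $j\le4$ of the density of $\tilde u$ has $L^1$ norm $\tilde O(\kappa^j)$.

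In the new variables, the discontinuous terms $q$ do not depend on $t$. The other terms are smooth functions of $\theta(t)$, whose derivatives of order $j\ge1$ at fixed $\tilde u$ are also $\tilde O(\kappa^j)$. The mixed derivative of order $l$ is therefore $\tilde O(\kappa^l)$. ∎

**Lemma A.4.** *Let $d_n=\max\{\kappa,(p/n^2)^{1/3}\}$. W.o.p., every maximizer of $\Gamma_n$ on $\mathbb R^p$ satisfies $|\theta-L|\lesssim d_n$. For all $|t|\le1/\log n$, every maximizer on $\{\gamma^\top\theta=t\}$ satisfies $|\theta-L|\lesssim d_n+|t-\zeta|$.*

*Proof.* Lemmas A.1(b) and A.2(b) place all these maximizers in a ball of radius $o(1)$. By Lemma A.2(d),
$$\|\nabla^2\tilde\Gamma_n(\theta)-V\|\le C|\theta|+\tilde O(\sqrt\kappa)\qquad(|\theta|\le1).\tag{A.5}$$
Since $\nabla\tilde\Gamma_n(0)=-VL$, it follows that $|\nabla\tilde\Gamma_n(L)|\lesssim\kappa$. On a small fixed ball, Lemma A.3(a) and Young's inequality now give
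$$-C|\theta-L|^2-\tilde O(d_n^2)\le\Gamma_n(\theta)-\Gamma_n(L)\le-c|\theta-L|^2+\tilde O(d_n^2).$$
Compare the maximizers with $L$ and with $L+(t-\zeta)\gamma$, respectively. ∎

In particular, $\hat\theta_n$ maximizes $\Gamma_n$ on all of $\mathbb R^p$ w.o.p. If $p$ is below $\sqrt n$ by a large enough power of $\log n$, Lemma A.4 already implies Theorems 2.2 and 2.3. Passing to subsequences, we assume from now on that
$$n^{-1/2}\lesssim\kappa,\qquad\text{and hence}\qquad d_n\lesssim\kappa.\tag{A.6}$$

The last lemma controls the criterion as seen by a single observation. Define
$$\nu_i(u;\theta)=\frac1{n-1}\sum_{j\ne i}q(Y_i,u;Y_j,U_{j\theta})-T_\theta(Y_i,u).$$

**Lemma A.5.** *Let $\sqrt\kappa\le\delta\lesssim\sqrt\kappa$. W.o.p., for all $|\theta|\le\delta$, all $\theta'$, and all probability densities $g\le C$,*
$$\frac1n\sum_i\nu_i(U_{i\theta'};\theta)^2+\int\max_i\nu_i(u;\theta)^2g(u)\,du\lesssim\kappa^2.$$

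*Proof.* We may ignore errors in $\nu_i$ that are uniformly $\tilde O(\kappa)$. By Lemma A.2(a) and (b), we may thus restrict $u$ to $[-\log^3n,\log^3n]$, and round $u$ and $\theta$ to $n^{-5}$-nets. We may subtract $\nu_i(u;0)$, which is $\tilde O(n^{-1/2})$ by Hoeffding's inequality. As in Lemma A.3, we may drop the $\tilde O(p)$ observations with $|W_j^\top\theta|>\delta_1:=\delta\log n$.

What remains is the centered average of a function $g_{Y_i,u}(Z_j)$. This function is bounded by one and vanishes unless $|U_j-u|\le\delta_1$.

Cut the range of $u$ into cells of length $\delta_1$. By (A.6) there are at most $p$ cells. Let $M_r$ be the largest absolute value of the centered average, over all $i$ and all $u$ in cell $r$.

Fix a pair $(i_r,u_r)$ for each cell, and a unit vector $(a_r)$. The function $\sum_ra_rg_{Y_{i_r},u_r}$ is bounded by $C$, because the supports have bounded overlap. For the same reason, its second moment is at most $C\delta_1$. The selected observations $i_r$ contribute $O(\kappa)$ to its average. Condition on them and apply Bernstein's inequality to the others.

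The choices of $\theta$, of the pairs, and of $(a_r)$ in a $1/2$-net number $\exp\{\tilde O(p)\}$. A union bound gives
$$\Big(\sum_rM_r^2\Big)^{1/2}\lesssim\sqrt{\delta\kappa}+\kappa.$$
Each cell has mass $\tilde O(\delta)$ under $g$. By Lemma A.2(b), the same is true under the empirical law of $U_{\theta'}$. Both quantities in the lemma are therefore $\tilde O(\delta^2\kappa+\kappa^2)=\tilde O(\kappa^2)$. ∎

### A.4 Proofs of Theorems 2.2 and 2.3

We prove the two theorems together, in five steps. Let $v_*=V^{-1}\gamma/(\gamma^\top V^{-1}\gamma)$.

- For Theorem 2.2, take $(v,\alpha)$ from (2.1) and $s_0=0$. Let $\mathcal C$ be the $\sigma$-field generated by $(\mathbf Y,\mathbf G)$.
- For Theorem 2.3, take $v=v_*$, $\alpha=0$ and $s_0=B_\gamma/n$. Let $\mathcal C$ be generated by $(\mathbf Y,\mathbf W)$.

In both cases put $\xi(z)=v^\top w-\alpha u$ and $\lambda=-v^\top Vv$. Then $\gamma^\top v=1$, $|v|+|\alpha|\le C$, and $c\le\lambda\le C$.

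**Step 1. The profile criterion and a change of measure.**

Let $\mathcal S(\mathbf u)$ be the criterion in (1.1), evaluated at index values $\mathbf u$. Define
$$\Phi(\mathbf u)=\max_{b\perp\gamma}\mathcal S(\mathbf u+\mathbf Gb).$$
As a function of $\mathbf u$, it is determined by $(\mathbf Y,\mathbf G)$, and it has the invariance required by Theorem 2.1. Put
$$t(s)=\int_0^se^{\alpha r}dr,\qquad U^s=e^{-\alpha s}\{U+t(s)v^\top W\},\qquad Z^s=(Y,U^s,W).$$
This is a flow, with $dU^s/ds=\xi(Z^s)$. Ranks are scale invariant, so
$$N(s):=\Phi(\mathbf U^s)=\max\{\Gamma_n(\theta):\gamma^\top\theta=t(s)\}.$$
Define $\hat s$ by $t(\hat s)=\gamma^\top\hat\theta_n$. W.o.p. $\hat s$ maximizes $N$. By Lemma A.4, there is a deterministic $\bar s\lesssim\kappa$ such that $|\hat s|+|s_0|+n^{-1/2}\log n\le\bar s/2$ w.o.p. Below, $|s|\le\bar s$.

The conditional density $f_s$ of $U^s$ given $(Y,W)$ also satisfies Assumption 3. Let $\ell_s$ be its score. For small $t$,
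$$|\log(f_{s+t}/f_s)|\le C|t|\{1+\ell_s^2+u^2+(v^\top w)^2\}.$$
For each fixed $r$, the likelihood ratio is therefore within $C|t|$ of one in $L^r$. Having mean one, it has $r$th moment at most $1+Ct^2$. Similarly, a shift of $U^s_i$ by $c_i$ has a likelihood ratio with conditional $r$th moment at most $e^{Cc_i^2}$. Multiplying over observations and using Hölder's inequality gives the following fact.

> **(LR)** Let $|t|\le n^{-1/2}$, and let $\mathbf c$ be a function of $\mathbf Y$ with $|\mathbf c|\le1$. The law of $(\mathbf Y,\mathbf U^{s+t}+\mathbf c,\mathbf W)$ has a density with respect to that of $(\mathbf Y,\mathbf U^s,\mathbf W)$, with $L^4$ norm at most $C$.

**Step 2. Applying Theorem 2.1.**

Let $\Pi=I-\gamma\gamma^\top$ and $A=-V^{-1}+v_*\gamma^\top V^{-1}$. The matrix $A$ is symmetric, with $\Pi A=A$ and $\Pi VA=-\Pi$. Define
$$\psi_i(x)=G_iT_0'(Y_i,x)+\Pi\dot T_0(Y_i,x),\qquad \bar\psi(\mathbf u)=\frac1n\sum_i\psi_i(u_i),$$
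$$Q(\mathbf u)=\frac1n\sum_iT_0(Y_i,u_i)+\frac12\bar\psi(\mathbf u)^\top A\bar\psi(\mathbf u),\qquad \rho=\Phi-Q.$$
Note that $\psi_i(U_i)=\Pi\nabla\tau(Z_i)$, so that $b_0:=A\bar\psi(\mathbf U)=L-\zeta v_*$.

We use the conditional law of $\mathbf U^s$ given $\mathcal C$. Its coordinates are independent. Their densities are mixtures of the $f_s$, so they are bounded and have bounded Fisher information. We claim that w.o.p., at $\mathbf u=\mathbf U^s$,
$$|\mathbf G^\top\nabla Q|\lesssim\kappa,\qquad \mathcal V\lesssim\kappa^2/n.\tag{A.7}$$

For the first bound, write
$$\mathbf G^\top\nabla Q=\frac1n\sum_iG_iT_0'(Y_i,u_i)+\Big\{\frac1n\sum_iG_i\psi_i'(u_i)^\top\Big\}A\bar\psi .$$
Each average here changes by $\tilde O(|s|)$ between $\mathbf U$ and $\mathbf U^s$. This is because $\max_i|U_i^s-U_i|\lesssim|s|$ and $\|\mathbf W\|\le C\sqrt n$. At $\mathbf U$, the first term is $\bar\psi+\tilde O(n^{-1/2})$, since $\dot T_0(Y,U)$ is centered and bounded in norm. The matrix in braces is $\Pi V\Pi+\tilde O(\sqrt\kappa)$, by (A.3) and Lemma A.2(d). The leading terms cancel, and $|\bar\psi|\lesssim\sqrt\kappa$.

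For the second bound, let $\hat b$ attain $\Phi(\mathbf U^s)$, and put $\theta_s=t(s)v+e^{\alpha s}\hat b$. Lemma A.4 gives $|\theta_s-L|\lesssim\kappa$. Replace $u_i=U_i^s$ by $x$. Since $\hat b$ remains feasible, $\rho$ increases by at least
$$F_i(x):=\frac1n\Big[e_i(\cdot)+\nu_i\big(e^{\alpha s}(\cdot+G_i^\top\hat b);\theta_s\big)\Big]_{u_i}^{x}-\frac1{2n^2}\{\psi_i(x)-\psi_i(u_i)\}^\top A\{\psi_i(x)-\psi_i(u_i)\},\tag{A.8}$$
where $[g]_u^x=g(x)-g(u)$ and
$$e_i(x)=T_{\theta_s}\big(Y_i,e^{\alpha s}(x+G_i^\top\hat b)\big)-T_0(Y_i,x)-\psi_i(x)^\top A\bar\psi(\mathbf U^s).$$

The vectors $b_1=e^{\alpha s}\hat b-b_0$, $b_2=A\bar\psi(\mathbf U^s)-b_0$ and $\theta_s-b_0$ all have norm $\tilde O(\kappa)$. Moreover, $\psi_i(x)^\top b_0$ is the first-order Taylor term of $T_{b_0}(Y_i,x+G_i^\top b_0)$. By Lemma A.2(c), $|b_0|+\max_i|G_i^\top b_0|\lesssim\sqrt\kappa$. Hence
$$|e_i(x)|+|e_i''(x)|\lesssim\kappa(1+|x|)+|G_i^\top b_1|+|G_i^\top b_2|.\tag{A.9}$$
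The last term of (A.8) is $\tilde O(\kappa/n)$. Now $\mathcal V$ is at most the sum over $i$ of the mean of $F_i(x)^2$, where $x$ is the redrawn coordinate. So (A.9), the bound on $\|\mathbf W\|$, and Lemma A.5 prove (A.7).

Put
$$J=\lceil\log^2n\rceil,\qquad \Lambda=(\log n)^{c_1},\qquad k=\lceil\Lambda n\kappa^2\rceil.$$
We choose $c_1$ large, and then $C_0$ large relative to $c_1$. The exponents hidden in $\lesssim$ depend on neither constant. In particular, $3\le k\le p/\log^2n$.

Let $\mathcal G\in\mathcal C$ be the event that Lemma A.2(e) holds and $\|\mathbf G\|^2\le Cn$. For Theorem 2.3, require also that $\max_i|\xi(Z_i)|\le\log n$. Then $\mathbb P(\mathcal G)\to1$. From now on, all norms and expectations involving $\bar\rho$ are restricted to $\mathcal G$.

Let $\bar\rho_s$ be the function given by Theorem 2.1, with $\mu=cp$. At $\mathbf U^s$, (A.7) yields
$$\big\||\nabla\bar\rho_s|\big\|_2\lesssim\sqrt{\kappa/n},\qquad \|\rho-\bar\rho_s\|_2\le\frac1{n\log^2n},\tag{A.10}$$
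$$\mathbb P\Big(\mathcal G\cap\Big\{\rho-\bar\rho_s>\frac1{n\log^2n}\Big\}\Big)\le Ce^{-J/2}.\tag{A.11}$$
For (A.11), we first bound the conditional norm $\|\mathcal V\|_{J/2}$ by Markov's inequality.

The next two steps establish a substitute for the first-order condition. With $\xi_i=\xi(Z_i^s)$,
$$\Big\|\sum_i\xi_i\,\partial_i(\bar\rho_s+Q)(\mathbf U^s)-\lambda(\zeta+s_0-s)\Big\|_{4/3}\le\frac{n^{-1/2}+|s-s_0|}{\log^2n}.\tag{A.12}$$
In both steps we write $\bar\rho=\bar\rho_s$ and
$$\dot Q=\sum_i\xi_i\partial_iQ=\mathbb P_ng(Z^s)+\dot\psi^\top A\bar\psi,\qquad g=\xi T_0',\quad \dot\psi=\frac1n\sum_i\xi_i\psi_i'(U_i^s).$$
By Lemma A.1(c), $\mathbb Eg(Z)=0$. At $s=0$, the vector $\dot\psi$ has mean $\Pi Vv$.

**Step 3. Proof of (A.12) for Theorem 2.2.**

Let $m_s$ and $\phi_s$ be the conditional means of $\xi(Z^s)$ and $(\xi\ell_s)(Z^s)-\alpha$, given $(Y,U^s,G)$. We first show that
$$\|m_s\|_8+\|\phi_s\|_8\le C\eta_s,\qquad \eta_s=\eta+|s|.\tag{A.13}$$
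At $s=0$, we have $\phi_0=\partial_um+m\,\mathbb E(\ell\mid Y,U,G)$, so $\|\phi_0\|_9\le C\eta$. Under the law of $Z^s$, the variable $(\xi-m)f_0/f_s$ has conditional mean zero. Thus $m_s$ is the conditional mean of $mf_0/f_s+\xi(1-f_0/f_s)$. The moment bounds of Step 1 and Hölder's inequality give the claim for $m_s$. The same argument applies to $\phi_s$, since $\|\xi(\ell_s-\ell_0)\|_8\le C|s|$.

Write $m_i,\phi_i$ for the values of $m_s,\phi_s$ at observation $i$. Decompose
$$\sum_i\xi_i\partial_i\bar\rho=\sum_i(\xi_i-m_i)\partial_i\bar\rho+\sum_i(1-E_i)(m_i\partial_i\bar\rho)+\sum_iE_i(m_i\partial_i\bar\rho).$$

*First sum.* Given $\mathcal C$ and $\mathbf U^s$, the gradient is fixed, and the $\xi_i-m_i$ are independent and centered. Their largest conditional standard deviation has $L^4$ norm $\tilde O(1)$. By (A.10), the sum has $L^{4/3}$ norm $\tilde O(\sqrt{\kappa/n})$.

*Second sum.* Split $m_i$ according to whether $|m_i|\le x:=\eta_s(n/k)^{1/4}$. The bounded part yields a sum of degree at most $k$, to which (A.2) applies. The other part has $L^4$ norm at most $\|m_s\|_8^2/x$, and we use Hölder's inequality term by term. The $L^{4/3}$ norm is thus
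$$\lesssim\big(x\sqrt k+\sqrt n\,\eta_s^2/x\big)\sqrt{\kappa/n}\lesssim\Lambda^{1/4}\eta_s\kappa.$$

*Third sum.* Integration by parts gives $E_i(m_i\partial_i\bar\rho)=-E_i\{\phi_i(1-E_i)\bar\rho\}$. By (A.1), (A.7) and (A.13), the sum has $L^{4/3}$ norm at most $C\eta_s(n\,\mathbb E\mathcal V)^{1/2}\lesssim\eta_s\kappa$.

It remains to evaluate $\dot Q$. The vector $\Pi\partial_u\nabla\tau$ is a function of $(Y,U,G)$. So (A.3) gives
$$|\Pi Vv|=|\mathbb E(m\,\Pi\partial_u\nabla\tau)|\le C\eta.$$
Next, $v^\top\nabla\tau=g-\chi$, where
$$\chi(y,u)=\mathbb E\{a(y,Y)(v^\top W-\alpha u)f(u\mid Y,W)\}=f_U(u)\,\mathbb E\{a(y,Y)\,m\mid U=u\},$$
and $f_U$ is the density of $U$. Thus $\chi(Y,U)$ is centered with $L^2$ norm $O(\eta)$, and $|\partial_u\chi|\le C(1+|u|)$. By (A.3),
$$\mathbb E(\xi\,\partial_ug)=-\lambda+\mathbb E(m\,\partial_u\chi)=-\lambda+O(\eta).$$
Also $\mathbb P_nv^\top\nabla\tau=\lambda\zeta-(\Pi Vv)^\top(L-\zeta v)$, and the last term has $L^2$ norm $O(\eta n^{-1/2})$. A Taylor expansion in $s$ gives, in $L^2$,
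$$\mathbb P_ng(Z^s)=\lambda(\zeta-s)+\tilde O\{(\eta+\kappa)(n^{-1/2}+|s|)\}.$$

Finally consider $\dot\psi^\top A\bar\psi$. At $s=0$ its mean is $n^{-1}\mathbb E(m\,\psi_1'^\top A\psi_1)=O(\eta\kappa)$. By Lemma A.2(f), its standard deviation is $O\{(\eta+\sqrt\kappa)n^{-1/2}\}$. Moving from $0$ to $s$ changes it by $\tilde O\{(\eta+\sqrt\kappa)|s|\}$.

The left side of (A.12) is therefore
$$\lesssim(\eta+\sqrt\kappa)(n^{-1/2}+|s|)+\Lambda^{1/4}(\eta+|s|)\kappa.$$
By hypothesis, $\kappa$ and $\eta\kappa\sqrt n$ are at most $(\log n)^{-C_0}$. By (A.6), $\eta\lesssim\eta\kappa\sqrt n$. This proves (A.12).

**Step 4. Proof of (A.12) for Theorem 2.3.**

Now $\xi_i$ is $\mathcal C$-measurable and $Vv=-\lambda\gamma$. All error terms in this step are in $L^2$. By (A.2) and (A.10),
$$\sum_i\xi_i(1-E_i)\partial_i\bar\rho=\tilde O(\sqrt\Lambda\,\kappa^{3/2}).$$
We must show that $\mathcal D=\sum_i\xi_iE_i\partial_i\bar\rho$ is close to $\Omega=\lambda(\zeta+s_0-s)-\dot Q$. We bound $\mathcal D$ from both sides by finite differences.

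Let $h=\pm\sqrt\kappa$ and $F_i^h=F_i(U_i^s+h\xi_i)$. By (A.9) and Lemma A.5, $\sum_i\|F_i^h\|_2^2\lesssim\kappa^2/n$. We claim that
$$h^{-1}\sum_iF_i^h=\Omega+\tilde O(\kappa^{3/2}).\tag{A.14}$$

Write $\theta=\theta_s$. The last term in (A.8) contributes $\tilde O(|h|\kappa)$. By (A.9), the terms $e_i$ contribute
$$\mathbb P_n\{\xi T'_\theta(Y,U_\theta)\}-\dot Q+\tilde O(|h|\kappa).$$
The terms $\nu_i$ contribute exactly
$$h^{-1}\{R_n(\theta+hv,\theta)-R_n(\theta,\theta)\}+h^{-1}(\mathbb P_n-\mathbb P)(T_{\theta+hv}-T_\theta)(Y,U_\theta).$$
Since $|\theta-L|\lesssim\kappa$, the two parts of Lemma A.3 show that both values of $R_n$ are $\tilde O(\kappa^2)$.

In the second term, write the difference quotient as $v^\top\dot T_\theta(Y,U_\theta)+h\pi(Z;\theta)$, where $\pi$ is a bounded Taylor remainder. We have $(\mathbb P_n-\mathbb P)\pi(\cdot\,;0)\lesssim n^{-1/2}$. Lemma A.2(d), applied to $\nabla\pi$, then gives $(\mathbb P_n-\mathbb P)\pi(\cdot\,;\theta)\lesssim\kappa$. By Lemma A.1(c), the contributions add up to
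$$h^{-1}\sum_iF_i^h=v^\top\nabla\tilde\Gamma_n(\theta)-\dot Q+\tilde O(\kappa^{3/2}).$$

By (A.5), $v^\top\nabla\tilde\Gamma_n(\theta)=v^\top\nabla\tilde\Gamma_n(L)+\lambda(\zeta-s)+\tilde O(\kappa^{3/2})$. Expand around $0$, applying Lemma A.2(d) to $\nabla^3\tau[v,\cdot,\cdot]$. This gives
$$v^\top\nabla\tilde\Gamma_n(L)=\{(\mathbb P_n-\mathbb P)\nabla^2\tau\}[v,L]+\tfrac12\nabla^3\Gamma[v,L,L]+\tilde O(\kappa^{3/2}).$$
Recall that $v=-\lambda V^{-1}\gamma$. By Lemma A.2(f), the two explicit terms have total mean $\lambda B_\gamma/n=\lambda s_0$. Their standard deviation is $O(\sqrt p/n)=\tilde O(\kappa^{3/2})$. This proves (A.14).

Let $\mathcal D_0=-\sum_i\xi_iE_i\{\ell_s(Z_i^s)\rho\}$. For $|x|\le1$, the function $f_s(u-x)/f_s(u)-1+x\ell_s(u)$ is centered and has conditional $L^2$ norm $O(x^2)$. Let $\rho_i^h$ be $\rho$ with its $i$th argument shifted by $h\xi_i$. Then (A.1) and (A.7) give
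$$\mathcal D_0=h^{-1}\sum_iE_i(\rho_i^h-\rho)+\tilde O(\kappa^{3/2}).$$
We know that $\rho_i^h-\rho\ge F_i^h$. For $h>0$, (A.14) therefore yields
$$\mathcal D_0\ge\Omega-h^{-1}\sum_i(1-E_i)F_i^h+\tilde O(\kappa^{3/2}).\tag{A.15}$$
For $h<0$ the reverse inequality holds.

The operator $E_i\partial_i$ lowers degrees by one. Hence $\mathcal D=\mathcal M\mathcal D_0$, where $\mathcal M$ multiplies components of degree $j$ by $1(j<k)\{1+(j+1)/k\}^{-J}$. In operator norm, $\mathcal M$ is within $2^{-J}$ of $\{1+(1+\mathcal L)/k\}^{-J}$, which is an order-preserving contraction. Apply the latter operator to (A.15) and to its reverse, and use (A.2). We obtain
$$\mathcal D=\mathcal M\Omega+\tilde O\big\{\kappa^{3/2}+|h|^{-1}(k\kappa^2/n)^{1/2}\big\}=\mathcal M\Omega+\tilde O(\sqrt\Lambda\,\kappa^{3/2}).$$

The variable $\Omega$ has degree at most two. Since $\Pi Vv=0$, it also has $\|\Omega\|_2\lesssim\kappa$. Thus
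$$\|\Omega-\mathcal M\Omega\|_2\le3J\|\Omega\|_2/k\lesssim n^{-1/2}/\Lambda.$$
By hypothesis, $\sqrt n\,\kappa^{3/2}\le(\log n)^{-C_0}$. This proves (A.12).

**Step 5. From the derivative to the maximizer.**

Let $s_j=s_0+jn^{-1/2}$, and consider the intervals $[s_j,s_{j+1}]$ contained in $[-\bar s,\bar s]$. On each such interval put
$$N_j(s)=(\bar\rho_{s_j}+Q)(\mathbf U^s),\qquad \Psi(s)=\lambda\{\zeta(s-s_0)-(s-s_0)^2/2\}.$$

Apply (A.10) and (A.12) at $s_j$, with the data $Z_i^t$ in place of $Z_i$, where $0\le t\le n^{-1/2}$. By (LR) and Hölder's inequality, the bounds continue to hold in $L^1$. By (A.3), this substitution turns $\zeta$ into $\zeta-t$, up to $O(1/n)$ in $L^1$. For $s\in[s_j,s_{j+1}]$ we obtain
$$\mathbb E|N_j'(s)-\Psi'(s)|\le\frac{C(1+|j|)}{\sqrt n\log^2n},\qquad \mathbb E|N(s)-N_j(s)|\le\frac C{n\log^2n}.\tag{A.16}$$

Let $\varepsilon_j$ be the integral of $|N_j'-\Psi'|$ over the interval, plus the values of $|N-N_j|$ at its two ends. Then $\mathbb E\sum_j\varepsilon_j/(1+j^2)\le C/(n\log n)$. Telescoping from $s_0$ gives, uniformly in $j$ and $s\in[s_j,s_{j+1}]$,
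$$N_j(s)=N(s_0)+\Psi(s)+o_P\{n^{-1}+(s-s_0)^2\}.\tag{A.17}$$

The second bound in (A.16) holds only for each fixed $s$. We must still exclude narrow peaks of $N$. Place a grid of mesh at most $n^{-20}$ in each interval, with at most $n^{20}$ points in total. Define $\mathbf c$ by
$$c_i=n^{-19}\,\#\{l:\mathsf o(Y_l)<\mathsf o(Y_i)\}.$$
We claim that w.o.p., for every $s$ and its nearest grid point $s'$ in the same interval,
$$N(s)\le\Phi(\mathbf U^{s'}+\mathbf c).\tag{A.18}$$

To see this, let $b$ attain $N(s)$. Put $\mathbf x=\mathbf U^s+\mathbf Gb$ and $\mathbf x'=\mathbf U^{s'}+\mathbf c+\mathbf Gb$. If $a(Y_i,Y_l)>0$, then $c_i-c_l\ge n^{-19}$ by Assumption 1(i). Also $\max_i|U_i^s-U_i^{s'}|\lesssim n^{-20}$. For such a pair, $x_i>x_l$ therefore implies $x_i'>x_l'$. The coordinates of $\mathbf U^{s'}+\mathbf c$ are almost surely distinct, so an arbitrarily small change of $b$ removes any ties in $\mathbf x'$. Every pair then contributes at least as much to the criterion at $\mathbf x'$ as at $\mathbf x$. This proves (A.18).

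By (A.11), (LR) and a union bound, with probability tending to one,
$$\Phi(\mathbf U^{s'}+\mathbf c)\le(\bar\rho_{s_j}+Q)(\mathbf U^{s'}+\mathbf c)+\frac1{n\log^2n}$$
at all grid points. The gradient of $\bar\rho_{s_j}+Q$ at $\mathbf U^{s_j}$ has $L^2$ norm $O(1)$, and $|\mathbf c|\le n^{-17.5}$. By (LR), dropping $\mathbf c$ on the right costs $O(n^{-17.5})$ in $L^{4/3}$. The maximum of this cost over the grid is $O_P(n^{15-17.5})=o_P(1/n)$. Together with (A.17), this gives, uniformly in $s$,
$$N(s)\le N(s_0)+\Psi(s)+o_P\{n^{-1}+(s-s_0)^2\}.$$

By (A.16) and (A.17), equality holds at $s=s_0+xn^{-1/2}$ for each fixed $x$. Put $\hat x=\sqrt n(\hat s-s_0)$. Since $\hat s$ maximizes $N$, every finite set $\mathcal X\subset\mathbb R$ satisfies
$$(\hat x-\sqrt n\,\zeta)^2\le\min_{x\in\mathcal X}(x-\sqrt n\,\zeta)^2+o_P(1+\hat x^2).$$
The sequence $\sqrt n\,\zeta$ is tight, so $\hat s=s_0+\zeta+o_P(n^{-1/2})$. Finally, $\gamma^\top\hat\theta_n=t(\hat s)=\hat s+O(|\alpha|\hat s^2)$. Lemma A.1(d) completes both proofs. ∎

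### A.5 Proof of Theorem 2.4

Let $B=0$ under Theorem 2.2, and let $B=B_\gamma$ under Theorem 2.3. The relevant theorem also applies to each block. Let $\zeta_l$ be the average of $\gamma^\top\varphi$ over block $l$. Then
$$\gamma^\top(\hat\theta^{(l)}-\theta_0)=\zeta_l+KB/n+o_P(n^{-1/2}).$$
The bias cancels both in $\hat\theta^{\rm J}$ and in $\widehat{\rm se}$, and $\gamma^\top(\hat\theta^{\rm J}-\theta_0)=K^{-1}\sum_l\zeta_l+o_P(n^{-1/2})$. The variables $\sqrt{n/K}\,\zeta_l/\sigma_\gamma$ are independent and asymptotically standard normal. Both limits follow. ∎

### A.6 Proofs in Section 3

In all three models, $Y$ is independent of $X$ given $U$. Assumption 1(i) holds with $\mathsf o(y)=y$, or with $\mathsf o(y)=\tilde y$ in Section 3.3.

*Assumption 3.* As a function of $u$, the density $f(u\mid y,w)$ is proportional to the density $f(u\mid w)$ of $U$ given $W$, times a likelihood. The likelihood is either a shifted error density or $\mathbb P(u+\epsilon\in\mathcal J)$ for an interval $\mathcal J$. The first case is immediate.

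For logistic errors with distribution function $F$, use $F(x)-F(x')=F(x)\{1-F(x')\}(1-e^{x'-x})$. For normal errors, the log-likelihood is $-u^2/2$ plus a cumulant generating function. Its derivatives are cumulants of truncated normal laws with unit scale. These laws are strongly log-concave, so their cumulants of orders 2 to 5 are uniformly bounded.

*Assumption 1(ii).* Let $\bar a(u,u')=\mathbb E\{a(Y,Y')\mid U=u,U'=u'\}$, so that $\bar a(u,u)=0$. In Sections 3.1 and 3.2, $\bar a(\cdot,u')$ is a bounded, nonconstant, nondecreasing function smoothed by the error density. In Section 3.3, it is an average of such functions, with $\min(\cdot,\mathsf c,\mathsf c')$ in the role of $D$. Hence $\partial_1\bar a$ is positive and continuous, and Assumption 1(ii) follows.

*Assumption 1(iii).* Here $\nabla\tau(z)=T_0'(y,u)\{w-\mathbb E(W\mid U=u)\}$. Substituting in (A.3) gives the formula of Sherman (1993):
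$$-b^\top Vb=\int\partial_1\bar a(u,u)\,{\rm Var}(b^\top W\mid U=u)\,f_U(u)^2\,du.$$
For a large constant $r$, the set $\mathcal W=\{w:\mathbb P(|U|\le r\mid W=w)\ge1/2\}$ has probability close to one. For $w\in\mathcal W$, we have $f(u\mid w)\ge1/(4r)$ at some $|u|\le r$. The score is bounded at that point, by the proof of Lemma A.1(a). The bound on the second derivative of $\log f$ then gives $f(u\mid w)\ge c$ on $[-1,1]$.

For $|u|\le1$ and unit $b$, it follows that $f_U(u)\ge c$ and
$$f_U(u)\,{\rm Var}(b^\top W\mid U=u)\ge c\min_x\mathbb E\{(b^\top W-x)^2\,1(W\in\mathcal W)\}.$$
By Assumption 2(i), the right side is bounded away from zero if $r$ is large. Hence $\lambda_{\min}(-V)\ge c$.

*Linearity.* We have $m=\mathbb E(\xi\mid U,G)$. Under Condition 2(a), conditional means given linear functions of $X$ are linear. Under (b), $(U,G)$ is linearly equivalent to $X_B$ together with a linear image of the Gaussian vector. Under (c), it is linearly equivalent to the other regressors. In each case $\mathbb E(\gamma^\top W\mid U,G)$ is linear, so $\eta=0$. The corollaries follow from Theorems 2.2–2.4. ∎
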